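# The Homflypt skein algebra of a surface and the Hall algebra of its Fukaya category

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Homflypt skein algebra of a compact oriented surface does not depend on the framing variable. For the torus this follows from the presentation of Morton and Samuelson. For every surface with boundary we then identify the skein algebra with the spherical Hall algebra of the 2-periodic Fukaya category over a finite field, as predicted by Morton–Samuelson and Cooper–Samuelson.

As an application, we obtain an orthonormal basis of these algebras which is permuted by the mapping class group.

## 1. Introduction

This paper relates two algebras attached to an oriented surface $S$. One is spanned by links in $S\times I$, and the other counts extensions between curves in the Fukaya category of $S$. We describe each in turn and state the results.

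### 1.1. The Homflypt skein algebra

Put $z=s-s^{-1}$ and $R=\mathbb Z[z^{\pm1},v^{\pm1}]$. The skein algebra $H(S)$ is spanned over $R$ by framed oriented links in $S\times I$, subject to
$$L_+-L_-=zL_0,\qquad \text{positive curl}=v^{-1},\qquad \text{trivial circle}=\delta:=\frac{v^{-1}-v}{z}.$$
The product $DE$ places $D$ above $E$. These relations hold for quantum $GL_N$ when $v=s^{-N}$, so $v$ records the rank.

For the torus, after inverting the elements $s^r-s^{-r}$, Morton and Samuelson [MS] found the presentation
$$[P_{\mathbf x},P_{\mathbf y}]=(s^d-s^{-d})P_{\mathbf x+\mathbf y},\qquad d=\det[\mathbf x\ \mathbf y].$$
The variable $v$ does not appear. There is no evident reason for this to persist on other surfaces, where smoothing the crossings of two essential curves creates curls and trivial circles. We show that their contributions always cancel.

A link in an infinite cyclic cover of $S$ gives a link in $S\times I$, by stacking the sheets in their natural order. A *tower link* is a link obtained from closed braids around essential simple curves by repeating this operation and taking products. Let $H^\circ(S)$ be the $\mathbb Z[z]$-span of the tower links. Our first result is the following (see Proposition 2.3 and Theorem 3.1).

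**Theorem 1.** *Let $S$ be a compact connected oriented surface, closed or not, other than the sphere and the torus. Then $H^\circ(S)$ is free over $\mathbb Z[z]$, and the natural map*
$$R\otimes_{\mathbb Z[z]}H^\circ(S)\longrightarrow H(S)$$
*is an isomorphism of algebras.*

Thus the specializations of $H(S)$ at any two values of $v$ are isomorphic. The isomorphism fixes every essential simple closed curve and commutes with the mapping class group. In particular, for generic $s$ the $GL_N$ skein algebras of $S$, for all $N$, are quotients of a single algebra. This is an analogue for all surfaces, at $t=q$, of the surjections from the elliptic Hall algebra onto the spherical double affine Hecke algebras [SV].

### 1.2. The Hall algebra

Morton and Samuelson identified $H(T^2)$ with a specialization of the elliptic Hall algebra of [BS], and pointed out the resemblance to mirror symmetry. This led to the prediction, developed by Cooper and Samuelson [CS1, CS2], that the skein algebra of a surface is the Hall algebra of its Fukaya category. As for elliptic curves, one must take the spherical part of the Hall algebra.

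Let $S$ be compact with nonempty boundary, let $q$ be a prime power, and put $s=\sqrt q$. Every object of the $\mathbb Z/2$-graded compact Fukaya category of $S$ over $\mathbb F_q$ is a sum $\bigoplus_\gamma L_{\gamma,g_\gamma}$. Here $\gamma$ runs over primitive oriented closed curves, and $g_\gamma\in GL_{n_\gamma}(\mathbb F_q)$ is the monodromy of a local system. The Hall algebra has a basis $\langle X\rangle$ indexed by these objects (see Section 4).

For a finitely supported family of partitions $\boldsymbol\lambda=(\lambda_\gamma)$ with $|\lambda_\gamma|=n_\gamma$, put
$$\mathbf Q_{\boldsymbol\lambda}=\sum_{(g_\gamma)}\ \prod_\gamma\frac{\chi_{\lambda_\gamma}(g_\gamma)\,s^{\dim\mathfrak z(g_\gamma)}}{|GL_{n_\gamma}(\mathbb F_q)|}\ \Big\langle\bigoplus_\gamma L_{\gamma,g_\gamma}\Big\rangle .$$
Here $\chi_\lambda$ is the unipotent character indexed by $\lambda$, and $\mathfrak z(g)$ is the algebra of matrices commuting with $g$. The *spherical Hall algebra* $\mathrm{SH}_q(S)$ is the span of the $\mathbf Q_{\boldsymbol\lambda}$. We prove the following in Theorem 5.5 and Proposition 6.1.

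**Theorem 2.** *The space $\mathrm{SH}_q(S)$ is a subalgebra of the Hall algebra, and there is an isomorphism of $\mathbb C[v^{\pm1}]$-algebras*
$$H(S)\big|_{s=\sqrt q}\ \cong\ \mathrm{SH}_q(S)[v^{\pm1}].$$
*It sends an essential simple closed curve $\gamma$, decorated by the Schur element $Q_\lambda$, to the element $\mathbf Q_{\boldsymbol\lambda}$ whose only nonempty partition is $\lambda_\gamma=\lambda$.*

For closed surfaces of genus at least two we prove Theorem 1, but not the analogue of Theorem 2.

### 1.3. An invariant basis

The isomorphism gives an analogue, for every surface with boundary, of the Hadji–Morton basis of the skein of the annulus [HM]. Write $\boldsymbol\mu^*$ for $\boldsymbol\mu$ with all curves reversed. The following is proved in Propositions 6.1 and 6.2.

**Theorem 3.** *The basis $Q_{\boldsymbol\lambda}$ of $H(S)|_{s=\sqrt q}$ corresponding to the $\mathbf Q_{\boldsymbol\lambda}$ is permuted by the mapping class group. There is an invariant trace with $\operatorname{tr}(Q_{\boldsymbol\lambda}Q_{\boldsymbol\mu^*})=\delta_{\boldsymbol\lambda\boldsymbol\mu}$.*

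### 1.4. Earlier work

The closest precedent is due to Haiden [H1]. He constructed a homomorphism from the skein algebra of $\mathbb Z$-graded Legendrian links to the Hall algebra of the $\mathbb Z$-graded Fukaya category. He proved that it is an isomorphism for disks and injective for the annulus. His skein algebra has no variable $v$ and involves only gradable curves. In [H2] he described Legendrian tangles by complexes with flags, and asked for a $\mathbb Z/2$-graded version. Sections 5.1 and 5.2 adapt his dictionary.

Hall algebras of periodic odd Calabi–Yau categories were introduced by Gorsky and Haiden [GH], following Toën [To] and Bridgeland [Br]. They also anticipate periodic versions of the results of [H1, H2].

Our proof of Theorem 1 bounds the powers of $v$ from both sides. The one-sided bound is modelled on the Homflypt bound for the Thurston–Bennequin number of a Legendrian link; see [Ru] for the solid torus. Tower links satisfy both this bound and its mirror image.

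### 1.5. Summary

Section 2 introduces tower links and a basis of $H(S)$. Theorem 1 is proved in Section 3, which is purely topological. We define the Hall algebra in Section 4 and construct the isomorphism in Section 5. Section 6 treats simple curves, invariance and the trace.

## 2. Background

### 2.1. Notation

Surfaces are connected and oriented, and are never the sphere or the torus. They may be noncompact, since we need covers. A surface which is not closed is, up to a collar, the thickening of a locally finite ribbon graph, called a *spine*.

A conjugacy class in $\pi_1(S)$ is *primitive* if it is nontrivial and not a proper power. Every nontrivial class is $\gamma^n$ for a unique primitive $\gamma$ and $n\ge1$, and $\gamma\neq\gamma^{-1}$.

A *multipartition* $\boldsymbol\lambda$ assigns a partition $\lambda_\gamma$ to each primitive class, almost all of them empty. We identify it with the multiset of classes $\gamma^n$, where $n$ runs over the parts of $\lambda_\gamma$. The *type* of a link is the multipartition formed by its noncontractible components.

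### 2.2. The disk and the annulus

Consider a disk with incoming and outgoing points on its boundary. A *layered tangle* is a matching of incoming with outgoing points by chords, drawn at distinct heights. Choosing one order of heights for each matching gives an $R$-basis of the skein of the disk [T2].

In the annulus, let $A_n$ be the closure of $\sigma_1\cdots\sigma_{n-1}$, and put $A_\lambda=\prod A_{\lambda_i}$. The $\mathbb Z[z]$-span of the closed braids running along the core is the polynomial ring $\Lambda=\mathbb Z[z][A_1,A_2,\dots]$. A knot diagram of positive winding number becomes a closed braid, up to framing, when it is made descending from an outermost point [T1].

### 2.3. Towers

Let $p:\tilde S\to S$ be a $\mathbb Z$-cover, with a chosen generator $\tau$ of the deck group. Choose $f:\tilde S\to\mathbb R$ with $f(\tau a)=f(a)+1$. The embedding
$$\tilde S\times[0,\tfrac12]\to S\times\mathbb R,\qquad (a,t)\mapsto(p(a),f(a)+t)$$
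induces a linear map $\iota:H(\tilde S)\to H(S)$. It projects a diagram to $S$ and, at each new crossing, puts the strand from the higher sheet on top. For the trivial cover $S\times\mathbb Z$ this is the product in $H(S)$.

**Definition 2.1.** *Tower links* form the smallest family of links, in all surfaces, with the following properties.

1. The empty link, and any closed braid in an annular neighbourhood of a noncontractible simple closed curve, are tower links.
2. A product of tower links is a tower link.
3. If $L$ is a tower link in a connected $\mathbb Z$-cover, then $\iota(L)$ is a tower link.

Their $\mathbb Z[z]$-span $H^\circ(S)$ is a subring of $H(S)$, preserved by the mapping class group. The next lemma is the familiar tower argument (see [Ho]).

**Lemma 2.2.** *Let $\gamma$ be primitive or trivial, let $S_\gamma$ be the cover with fundamental group $\langle\gamma\rangle$, and let $Y\subset S_\gamma$ be compact. There is a sequence of connected $\mathbb Z$-covers $S_k\to\dots\to S_0=S$ and a lift $S_\gamma\to S_k$ which is injective on $Y$.*

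*Proof.* If $S$ is closed, first pass to a $\mathbb Z$-cover to which $\gamma$ lifts. We may then replace $S$ by a spine $\Gamma$, and $Y$ by a finite connected subgraph of $\Gamma_\gamma$ which carries its fundamental group. Let $Y_0$ be the image of $Y$ in $\Gamma$.

If $b_1(Y_0)>b_1(Y)$, choose a primitive class in $H^1(Y_0;\mathbb Z)$ which kills $\gamma$. Extend it to $\Gamma$ and lift to the associated cover. The new image of $Y$ has more vertices than $Y_0$, since otherwise it would give a section of the cover over $Y_0$.

The process therefore stops with $b_1(Y_0)\le b_1(Y)\le1$. By primitivity, $\pi_1(Y_0)=\langle\gamma\rangle$. Hence $Y_0$ lifts to $\Gamma_\gamma$, which gives a left inverse of $Y\to Y_0$. ∎

A *tower for* a primitive class $\gamma$ is a sequence of connected $\mathbb Z$-covers together with a lift of $\gamma$ to the top which is homotopic to a simple curve. Towers exist by the lemma. Decorating this simple curve by $f\in\Lambda$ and applying the maps $\iota$ gives an element $\gamma[f]\in H^\circ(S)$. It depends on the tower, but it is unchanged when the tower is prolonged.

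### 2.4. A basis

Fix an order on the primitive classes and a tower for each of them. Put
$$\mathsf B_{\boldsymbol\lambda}=\prod_\gamma\gamma[A_{\lambda_\gamma}].$$
The following is a form of Przytycki's theorem [Pr]. We include a proof because we need this particular basis. The argument for independence is that of Kalfagianni and Lin [KL].

**Proposition 2.3.** *The $\mathsf B_{\boldsymbol\lambda}$ form an $R$-basis of $H(S)$. A diagram $D$ is a $\mathbb Z[z,v^{\pm1},\delta]$-combination of those $\mathsf B_{\boldsymbol\mu}$ for which $\boldsymbol\mu$ is the type of $D$ or of a diagram obtained by smoothing some of its crossings.*

*Proof.* For the second statement, induction on the number of crossings allows us to switch crossings freely. Group the components by primitive root, stack the groups in the chosen order, and give each contractible component its own layer.

Lift the components with root $\gamma$ to $S_\gamma$. Prolong the tower for $\gamma$ until an annulus containing the lifts embeds at the top. Choose the crossings between different sheets as the tower prescribes, and choose the others so as to obtain a closed braid in the annulus. In the same way, each contractible component can be made trivial. This proves the second statement.

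For independence, embed $R$ in $\mathbb Q(N)((\hbar))$ by $s=e^\hbar$ and $v=e^{-N\hbar}$, so that $\delta=N+O(\hbar)$. Let $f_0(L)$ be an arbitrary function of the type of $L$, multiplied by $N$ for each contractible component. We extend it to an invariant $f=\sum f_k\hbar^k$ of unframed links satisfying
$$v^{-1}f(L_+)-vf(L_-)-zf(L_0)=0,\qquad f(L\sqcup\bigcirc)=\delta f(L).$$

Suppose that $f_0,\dots,f_{k-1}$ satisfy these equations modulo $\hbar^k$. Let $J(L_\times)$ be the coefficient of $\hbar^k$ in the left side of the first. We need $f_k(L_+)-f_k(L_-)=-J(L_\times)$. This can be solved if the signed sum of $J$ over the crossing changes in each generic loop of maps $\bigsqcup S^1\to S\times I$ is zero.

The sum vanishes around a link with two double points, because the first relation can be applied at the two crossings in either order. It vanishes around a cusp, because the second relation gives $J=0$ on a small kink. These are the strata of codimension two. So the sum is a homomorphism from the fundamental group of the space of maps to $\mathbb Q(N)$.

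Since $S$ is aspherical, this group is the product of the centralizers of the components. Take as base point a link whose contractible components are small unknots. Centralizers of nontrivial elements are cyclic, so a subgroup of finite index is generated by rotating the parameters of the essential components and dragging the small unknots around loops. These are isotopies, and hence the homomorphism is zero. The sum also vanishes along a path which renumbers the components, since some iterate of that path is a loop.

Thus $f_k$ exists, with a free constant for each homotopy class. The coefficient of $\hbar^k$ in $f(L\sqcup\bigcirc)-\delta f(L)$ is now a homotopy invariant. It can be removed by adjusting these constants, by induction on the number of components.

If $w$ denotes the writhe, then $D\mapsto v^{-w(D)}f(D)$ is a linear functional on $H(S)$. Apply it to a relation among the $\mathsf B_{\boldsymbol\lambda}$ and take the lowest order in $\hbar$. As $f_0$ is arbitrary, the relation is trivial. ∎

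## 3. Removing the variable $v$

By Proposition 2.3, Theorem 1 follows from the next statement.

**Theorem 3.1.** *Every tower link is a $\mathbb Z[z]$-combination of the $\mathsf B_{\boldsymbol\lambda}$.*

We prove this for surfaces with a spine in Sections 3.1 and 3.2. The closed case is deduced in Section 3.3.

### 3.1. Closures of layered tangles

The thickening of a spine $\Gamma$ is a union of disks and bands. A band meets the disks along two *sides*, indexed by its half-edges $h$ and $\bar h$. Cut the boundary of each disk between two sides. Order the sides, and any points on them, counterclockwise from the cut.

A *boundary datum* $\epsilon$ is a finite set of points on the sides. Each point is *even* (a strand leaves the disk) or *odd* (a strand enters). Let $\mathcal L_\epsilon$ be the $\mathbb Z[z]$-span of the layered tangles with this boundary.

Suppose chords $c,c'$ lie in adjacent layers. They commute if they are disjoint. If $c$ over $c'$ is a positive crossing, with smoothing $c_1c_2$, then
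$$cc'-c'c=z\,c_1c_2. \tag{3.1}$$
The smoothed matching has fewer crossings. So these relations express every layered tangle in any of the bases of Section 2.2, and each of those is a $\mathbb Z[z]$-basis of $\mathcal L_\epsilon$.

We use three operators at the positions $i,i+1$ of a side $h$.

- $\cup_{h,i}$ inserts a short chord.
- $\sigma_{h,i}$ attaches a crossing, with the strand from the old point $i+1$ on top. The crossing is positive if the two points have the same parity, and negative otherwise.
- $\cap_{h,i}$ joins two points of opposite parity by a cap and multiplies by $v$.

Let $T'$ be the layered tangle $T$ with the two ends exchanged. Then
$$\sigma_{h,i}T=\begin{cases}T'&\text{if $i+1$ is on a higher chord than $i$,}\\ vT'&\text{if $i$ and $i+1$ are joined.}\end{cases}\tag{3.2}$$
For a suitable layered tangle $T''$ we have
$$\cap_{h,i}T=\begin{cases}z^{-1}(1-v^2)T''&\text{if $i$ and $i+1$ are joined,}\\ vT''&\text{if their chords are in adjacent layers and are disjoint,}\\ v^2T''&\text{if their chords are in adjacent layers and cross negatively.}\end{cases}\tag{3.3}$$
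In each formula the listed tangles span $\mathcal L_\epsilon$. Notice that no negative power of $v$ occurs.

A *return* is a chord with both ends on one side. Let $\mathcal U_\epsilon\subset\mathcal L_\epsilon$ be the span of the layered tangles which have a return. By (3.2) we can write $\sigma=\sigma^0+v\sigma^1$, where both operators are defined over $\mathbb Z[z]$ and $\sigma^1$ takes values in $\mathcal U$.

Call $\epsilon$ *closed* if $h$ and $\bar h$ always carry equally many points, and their $i$th points have opposite parity. Its *dimension vector* $\mathbf n=(n_h)$ counts the even points on each side, and $m=\sum n_h$ is its number of strands.

The *closure* $\operatorname{cl}(T)$ joins the $i$th point of $h$ to the $i$th point of $\bar h$ by a strand at height $i$. Each band then carries a half twist. Sliding a crossing or a short chord through it gives
$$\operatorname{cl}(\sigma_{h,i}T)=\operatorname{cl}(\sigma_{\bar h,i}T),\qquad \operatorname{cl}(\cup_{h,i}T)=\operatorname{cl}(\cap_{\bar h,i}T),\tag{3.4}$$
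whenever the resulting boundary data are closed. In the second relation, the factor $v$ in $\cap$ comes from a negative curl in the band.

**Lemma 3.2.** *Every tower link is the closure of an element of some $\mathcal L_\epsilon$. For $\mathsf B_{\boldsymbol\lambda}$ we may take $\epsilon$ to have the dimension vector of the cyclically reduced paths representing $\boldsymbol\lambda$.*

*Proof.* The map $\iota$ takes the closure of a layered tangle to the closure of a layered tangle: order the points on each side, and the chords in each disk, first by sheet. This includes products.

By Lemma 2.2, it remains to consider closed braids around an embedded cycle of the graph. There all strands are parallel, so $\sigma$ and $\sigma^{-1}=\sigma-z$ preserve $\mathcal L_\epsilon$. ∎

### 3.2. Surfaces with a spine

Let $K$ be a field with a chosen element $z\ne0$. Define $M_K$ to be the quotient of
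$$\bigoplus_{\epsilon\text{ closed}}K[v]\otimes_{\mathbb Z[z]}\mathcal L_\epsilon$$
by the relations $\sigma_{h,i}T=\sigma_{\bar h,i}T$ and $\cup_{h,i}T=\cap_{\bar h,i}T$. Let $M_{\le m}$ be the submodule spanned by tangles with at most $m$ strands.

**Lemma 3.3.** *A layered tangle with $m$ strands and a return lies in $M_{\le m-1}$.*

*Proof.* Move the return to the top layer using (3.1). A chord which crosses it has an end on the same side, so each smoothed term still has a return. By induction on crossings we may assume that the return is on top, with ends $i<j$ on a side $h$.

If $j>i+1$, the tangle is $\sigma_{h,i}T$, where $T$ has the return $(i+1,j)$ on top. In $M_K$ this equals $\sigma_{\bar h,i}T$, which is a combination of layered tangles with the same shorter return on top. If $j=i+1$, apply the second relation. ∎

Let $C_{\mathbf n}$ be the sum of the $\mathcal L_\epsilon$ over closed $\epsilon$ of dimension vector $\mathbf n$, modulo the $\mathcal U_\epsilon$ and the relations $\sigma^0_{h,i}T=\sigma^0_{\bar h,i}T$. It is a finitely generated $\mathbb Z[z]$-module. Let $N_{\mathbf n}$ be the number of multipartitions of dimension vector $\mathbf n$.

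**Proposition 3.4.** *Suppose that $\dim K\otimes C_{\mathbf n}\le N_{\mathbf n}$ for all $\mathbf n$. Then closure is an isomorphism from $M_K$ onto the $K[v]$-span of the $\mathsf B_{\boldsymbol\lambda}$ in $K\otimes H(S)$.*

*Proof.* Lift the $\mathsf B_{\boldsymbol\lambda}$ by Lemma 3.2. We show by induction that the lifts with at most $m$ strands span $M_{\le m}$.

By Lemma 3.3, the spaces $K\otimes C_{\mathbf n}$ with $\sum n_h=m$ map to $M_{\le m}/M_{\le m-1}$ and generate it over $K[v]$. The $N_{\mathbf n}$ lifts are independent in $K\otimes C_{\mathbf n}$. Indeed, a relation would express a combination of them through shorter basis elements, contrary to Proposition 2.3. Hence they span $K\otimes C_{\mathbf n}$.

So the lifts span $M_K$, and their closures are independent. ∎

*Proof of Theorem 3.1 when $S$ is not closed.* At $z=0$ the order of the layers is immaterial. The relations of $C_{\mathbf n}$ then kill matchings with returns and allow us to permute the strands in each band. A matching without returns, up to such permutations, is a multiset of cyclically reduced closed paths. Thus $C_{\mathbf n}/zC_{\mathbf n}$ is generated by $N_{\mathbf n}$ elements. By semicontinuity of rank, Proposition 3.4 applies to $K=\mathbb Q(z)$.

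Write a tower link as $\sum c_{\boldsymbol\lambda}\mathsf B_{\boldsymbol\lambda}$. Lemma 3.2 and Proposition 3.4 give $c_{\boldsymbol\lambda}\in\mathbb Q(z)[v]$.

Now apply the mirror map, which switches all crossings and sends $(z,v)$ to $(-z,v^{-1})$. It preserves tower links, since it replaces each $\tau$ by $\tau^{-1}$. Up to an invertible matrix over $\mathbb Z[z]$, it takes our basis to the basis defined by the opposite order and the opposite towers. The previous paragraph holds for that basis too, so $c_{\boldsymbol\lambda}\in\mathbb Q(z)[v^{-1}]$.

Therefore $c_{\boldsymbol\lambda}$ is independent of $v$. It lies in $\mathbb Z[z,v^{\pm1},\delta]$, and setting $v=1$ shows that it lies in $\mathbb Z[z]$. ∎

### 3.3. Closed surfaces

Let $S$ be closed of genus at least two, with a hyperbolic metric. Each primitive $\phi\in H^1(S;\mathbb Z)$ defines a cover $S_\phi$ and a map $\iota_\phi$. We already know Theorem 3.1 for $S_\phi$. Let $F_\ell\subset H^\circ(S_\phi)$ be spanned by the basis elements whose type has total geodesic length at most $\ell$.

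**Lemma 3.5.** *In $H^\circ(S_\phi)$, consider a product $\gamma_1[f_1]\cdots\gamma_k[f_k]$ of total length $\ell$, where the $f_i$ are closed braids and the towers are arbitrary. Modulo $F_{<\ell}$ it equals $\prod_\gamma\gamma\big[\prod_{\gamma_i=\gamma}f_i\big]$, formed with the fixed towers and order.*

*Consequently the filtration is multiplicative and independent of these choices, and its associated graded ring is commutative.*

*Proof.* Draw the braids in thin parallel annuli along the geodesics. Keep the crossings of the braids away from the points where the geodesics cross. The two links have the same projection, and they differ only in small disks around those points. In such a disk, two strands cross once if their geodesics are transverse, and otherwise not at all.

By Proposition 2.3, the difference involves only types of smoothings in which a crossing in one of these disks has been smoothed. That disk then contains too few crossings for all its strands to go straight through. The smoothed link is therefore homotopic to a union of piecewise geodesics, of total length at most $\ell$, with a corner or a reversal. Its type has length less than $\ell$. ∎

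*Proof of Theorem 3.1 when $S$ is closed.* Filter $H^\circ(S)$ by the spans $G_\ell$ of the products $\iota_{\phi_1}(x_1)\cdots\iota_{\phi_k}(x_k)$ with $x_i\in F_{\ell_i}$ and $\sum\ell_i\le\ell$. The filtration is exhaustive, because every closed curve lifts to some $S_\phi$. The possible lengths form a discrete set. It therefore suffices to show that the symbols of the $\mathsf B_{\boldsymbol\lambda}$ span $\operatorname{gr}H^\circ(S)$.

*Step 1: each $\iota_\phi$ induces a $\tau$-invariant homomorphism of graded rings.* Comparing heights at the crossings gives
$$\iota_\phi(xy)=\iota_\phi(\tau^{-1}y\cdot x),\qquad \iota_\phi(x\cdot\tau^{-n}y)=\iota_\phi(x)\,\iota_\phi(y)\quad(n\gg0).\tag{3.5}$$
By the first identity and Lemma 3.5, the symbol of $\iota_\phi(x\cdot\tau^{-n}y)$ is independent of $n$. The second identity proves the claim.

So $\operatorname{gr}H^\circ(S)$ is generated by symbols of elements $\gamma[f]$. By Lemma 3.5 and $\tau$-invariance, such a symbol depends on the tower only through its first stage $\phi$. Denote it by $\gamma_\phi[f]$.

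*Step 2: $\gamma_\phi[f]$ is independent of $\phi$.* The classes killing $\gamma$ form a lattice of rank at least three. Any two of them lie in a rank two direct summand $\Pi$ of this lattice. Let $\hat S$ be the associated $\mathbb Z^2$-cover. Take a closed braid $f$, a lift $\hat\gamma$ of $\gamma$, and a diagram $D$ of $\hat\gamma[f]$ in $\hat S$.

For primitive $\eta\in\Pi$, the deck group of $\hat S\to S_\eta$ has two generators. Pushing $D$ down through $S_\eta$ thus gives two links $D_\eta^\pm$ in $S$, both with symbol $\gamma_\eta[f]$.

Each new crossing in the projection of $D$ compares two points which differ by a nonzero deck transformation $a\in\Pi^*$. Only finitely many $a$ occur. In $D^\pm_\eta$ this crossing is decided by the sign of $\eta'(a)$, where $\eta'$ is a slight rotation of $\eta$ in one direction or the other.

The rational lines $a^\perp$ cut $\Pi\otimes\mathbb R$ into sectors, and each open sector determines a single link. Hence $\gamma_\eta[f]$ is constant on the primitive vectors of each closed sector. Adjacent sectors share a primitive vector, so it is constant throughout.

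*Step 3.* Since $b_1(S)\ge4$, any two classes $\gamma,\gamma'$ are killed by a common $\phi$. By Steps 1 and 2, the symbols of $\gamma[f]$ and $\gamma'[f']$ commute, and the symbol of $\gamma[f]$ is multiplicative in $f$. The symbols of the $\mathsf B_{\boldsymbol\lambda}$ therefore span. ∎

**Remark 3.6.** The identities (3.5) telescope to give the commutation relation $[\iota x,\iota y]=\sum_{j\in\mathbb Z}\iota[x,\tau^jy]$.

The presentation in [MS] exhibits $H(T^2)$ as an enveloping algebra. Theorem 1 gives the following extension.

**Corollary 3.7.** *The algebra $H(S)$ is a bialgebra in which all essential simple closed curves are primitive elements. Over $\mathbb Q(z,v)$, the subalgebra which they generate is the universal enveloping algebra of the Lie algebra which they generate.*

*Proof.* Turaev [T3] constructed such a coproduct on $H(S)/(v-1)$. By Theorem 1 this quotient is $H^\circ(S)[z^{-1}]$, so the coproduct extends to $H(S)$. The second statement holds for primitive elements of any bialgebra over a field of characteristic zero. ∎

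## 4. The Hall algebra

From now on $S$ is compact with nonempty boundary, $k=\mathbb F_q$ and $s=\sqrt q$. We fix a finite spine $\Gamma$, with sides ordered as in Section 3.1. We also use covers of $\Gamma$, on which all objects have finite support. Complexes are finite-dimensional and $\mathbb Z/2$-graded. The shift $[1]$ reverses parity and changes the sign of odd maps.

### 4.1. The Fukaya category

An object $X$ of $\mathcal F(\Gamma)$ consists of the following data.

1. A graded space $V_h$ for each half-edge $h$.
2. An acyclic differential $d$ on $V_x=\bigoplus_{h\text{ at }x}V_h$ for each vertex $x$. It is *filtered*, meaning that it maps $V_h$ into $\bigoplus_{h'\le h}V_{h'}$. Its diagonal blocks make each $V_h$ a complex.
3. An isomorphism of complexes $V_h[1]\to V_{\bar h}$ for each edge, called a *gluing map*.

The complex $\operatorname{Hom}(X,Y)$ consists of the filtered maps whose diagonal blocks commute with the gluing maps.

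An acyclic complex with an $n$-step filtration is an object of the 2-periodic derived category of the $A_{n-1}$ quiver. So $\mathcal F(\Gamma)$ is the usual topological model of the compact Fukaya category, glued from these local categories (see [DK, HKK]).

Call $X$ *reduced* if all diagonal blocks of $d$ vanish. If one does not vanish, there is an odd endomorphism $t$ of $X$ for which $[d,t]$ has a nonzero idempotent diagonal block. Fitting's lemma then splits off a contractible summand. A homotopy equivalence between reduced objects is invertible on each $V_h$. Homotopy classes of objects are therefore the same as isomorphism classes of reduced objects.

On an oriented cycle graph, take $V_h=k^n$, even or odd according as the cycle leaves or enters a vertex through $h$. The differential at each vertex is an isomorphism between its two spaces. Going once around the cycle gives a monodromy $g\in GL_n(k)$. A primitive class $\gamma$ is represented by an immersion of a cycle into $\Gamma$, and taking direct sums over its fibres defines the object $L_{\gamma,g}$.

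For a complex $E$, let $r(E)$ be the rank of $d:E^0\to E^1$, and put
$$\kappa(E)=r(E)-\tfrac12\dim E^0=\tfrac12\dim E^0-\dim Z^0(E).$$
Write $\kappa(X,Y)=\kappa(\operatorname{Hom}(X,Y))$.

**Lemma 4.1.** *We have $\operatorname{Ext}^i(X,Y)\cong\operatorname{Ext}^{1-i}(Y,X)^*$ and $\kappa(X,Y)=\kappa(Y,X)$.*

*Proof.* Let $E=\operatorname{Hom}(X,Y)$ and $E'=\operatorname{Hom}(Y,X)$. They lie in the acyclic complexes $J$ and $J'$ of all linear maps between the vertex spaces, which are dual under the supertrace.

The contributions of $h$ and $\bar h$ to the supertrace cancel, so $E$ and $E'$ are orthogonal. Counting dimensions gives $E'=E^\perp$. Thus $J/E\cong E'^*$, which proves the first statement.

The annihilator of $E^0+Z^0(J)$ is $Z^0(E')$. Also $\dim Z^0(J)=\frac12\dim J^0=\frac12(\dim E^0+\dim E'^0)$. Therefore
$$\dim Z^0(E')-\dim Z^0(E)=\tfrac12(\dim E'^0-\dim E^0),$$
which is the second statement. ∎

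### 4.2. Products and induction

Let $\operatorname{Hall}(\Gamma)$ be the complex vector space with a basis $\langle X\rangle$ indexed by homotopy classes of objects. We define the product together with a counterpart of $\iota$.

Let $p:\tilde\Gamma\to\Gamma$ be a $\mathbb Z$-cover and let $X\in\mathcal F(\tilde\Gamma)$. Then $E=\operatorname{End}(p_*X)=\bigoplus_jE_j$, where $E_j\cong\operatorname{Hom}(X,\tau^jX)$ lowers the sheet by $j$. Put $E_+=\bigoplus_{j>0}E_j$.

Each $b\in E_+^1$ with $(d+b)^2=0$ defines an object $(p_*X)_b$. Let $\rho(b)$ and $\rho_+(b)$ be the increases in $r(E)$ and $r(E_+)$ when $d$ is replaced by $d+b$. Define
$$\operatorname{Ind}\langle X\rangle=\sum_{[b]}s^{2\rho_+(b)-\rho(b)}\,\langle(p_*X)_b\rangle,\tag{4.1}$$
where the sum is over such differentials $d+b$ up to conjugation by $1+E^0_+$.

This formula is invariant under quasi-isomorphisms of $E$ which preserve the grading by $j$. Such a map induces a bijection on the classes $[b]$, by the usual obstruction argument in increasing $j$. It preserves $\rho$ and $\rho_+$, since these are the total ranks, on even parts, of the higher differentials in the spectral sequences of the filtration by $j$. In particular, (4.1) is unchanged when a contractible summand is added to $X$.

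Take the trivial cover, with $X$ on the sheet above $Y$. Then (4.1) defines the Hall product
$$\langle X\rangle\langle Y\rangle=\sum_{\xi\in\operatorname{Ext}^1(X,Y)}s^{-\rho(\xi)}\,\langle(X\oplus Y)_\xi\rangle.\tag{4.2}$$

For calculations we rescale. Put $m(X)=\frac12\sum_h\dim V_h$ and
$$[X]=s^{m(X)/2-\kappa(X,X)}\langle X\rangle .$$

**Lemma 4.2.** *We have $\operatorname{Ind}[X]=s^{-\dim E_+^0}\sum_b[(p_*X)_b]$, where the sum is over all $b$. The product (4.2) is associative.*

*Proof.* By Lemma 4.1, $\kappa(E_j)=\kappa(E_{-j})$. So the value of $\kappa$ on $\operatorname{End}((p_*X)_b)$ is
$$\kappa(X,X)+2r(E_+)-\dim E^0_+ +\rho(b).$$
The class $[b]$ has $q^{r(E_+)+\rho_+(b)}$ elements. Substituting in (4.1) gives the formula. It shows that both bracketings of a triple product equal the induction from three sheets. ∎

**Remark 4.3.** In a $\mathbb Z$-graded 1-Calabi–Yau category, (4.2) is Toën's product twisted by the square root of the Euler form, after rescaling the basis. The exponent $\rho(\xi)$ includes the rank of the Massey product $f\mapsto\langle\xi,f,\xi\rangle$. The closed formula in the introduction of [GH] involves only the first differentials, and we do not rely on it.

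## 5. The isomorphism

We construct a map from $M_{\mathbb C}/vM_{\mathbb C}$ to the Hall algebra, first in the disks and then by gluing.

### 5.1. Tangles and flags

For a boundary datum $\epsilon$, let $V_x$ have a basis indexed by the points of the disk $x$. A map is *triangular* if it sends each point into the span of itself and earlier points. Let $\mathcal K_\epsilon$ have a basis $\{d\}$ indexed by acyclic triangular differentials, up to even triangular conjugation.

By Barannikov's normal form [Ba] (see also [H2]), these orbits correspond to matchings of even with odd points. The differential of a matching sends the later end of each chord to the earlier end. The matching is determined by the ranks of the maps $V_{\le j}\to V/V_{\le i}$.

For differentials $d,d'$ on disjoint sets of points, let $\mathfrak b(d,d')$ be the complex of triangular maps between them. Put
$$\{d\}*\{d'\}=s^{-\dim\mathfrak b^0}\sum_{b\in Z^1(\mathfrak b)}\{d+d'+b\}=s^{2\kappa(\mathfrak b)}\sum_{b\in H^1(\mathfrak b)}\{d+d'+b\}.$$
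This product is associative, and the proof of Lemma 4.1 applies to $\mathfrak b$. For a layered tangle $T$ with chords $c_1,\dots,c_m$ from top to bottom, put
$$\psi(T)=\{c_1\}*\dots*\{c_m\}.$$

We also define an operator on the spaces $\mathcal K_\epsilon$ by
$$\sigma_{h,i}\{d\}=s^{-e}\sum_{F}\{d,F\}.$$
Here $F$ runs over the graded $d$-stable complete flags in $V_h$ which differ from the standard flag exactly at step $i$, and $\{d,F\}$ is $d$ written in a basis adapted to $F$. We take $e=1$ if the points $i,i+1$ have the same parity, and $e=0$ otherwise.

**Lemma 5.1.** *The map $\psi$ is a well-defined isomorphism $\mathbb C\otimes\mathcal L_\epsilon\to\mathcal K_\epsilon$. It takes $\mathbb C\otimes\mathcal U_\epsilon$ onto the span of the matchings with a return, and $\psi\sigma^0_{h,i}=\sigma_{h,i}\psi$.*

*Proof.* For disjoint chords the complex $\mathfrak b$ is acyclic, so they commute by the symmetry of $\kappa$. Consider crossing chords $c=(13)$ and $c'=(24)$. The complex $\mathfrak b(c,c')$ is spanned by the map $3\mapsto2$.

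Suppose that $2$ and $3$ have opposite parity. Then $c$ over $c'$ is positive, $\kappa=0$, and nonzero extensions occur only in $c*c'$. They have the matching $(14)(23)$, for whose two chords $\kappa=\frac12$. Thus
$$c*c'-c'*c=(q-1)\{(14)(23)\}=z\,(14)*(23).$$
Suppose that $2$ and $3$ have the same parity. Then $c'$ over $c$ is positive, $\kappa=-\frac12$, and nonzero extensions occur only in $c'*c$. Thus
$$c'*c-c*c'=s^{-1}(q-1)\{(12)(34)\}=z\,(12)*(34).$$
This verifies (3.1), so $\psi$ is well defined.

Let $d_T$ be the differential of the matching of $T$, and let $\mathfrak b_+$ consist of the triangular maps which lower the layer. Then
$$\psi(T)=s^{-\dim\mathfrak b_+^0}\sum_{b\in\mathfrak b^1_+,\ (d_T+b)^2=0}\{d_T+b\}.$$
Adding $b$ can only increase the ranks which determine the matching. So $\psi$ is triangular with positive diagonal entries, and is an isomorphism. A return in $T$ gives a nonzero diagonal block in every $d_T+b$. The statement about $\mathcal U_\epsilon$ follows by counting dimensions.

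Finally we check the two cases of (3.2). If $i$ and $i+1$ are joined, the other graded flag is never stable, and both sides are zero. Otherwise, passing from $T$ to $T'$ removes from $\mathfrak b_+$ the matrix unit $t:i+1\mapsto i$.

If $t$ is odd, this selects exactly the differentials for which the other flag is stable. If $t$ is even, the set of differentials is unchanged and the prefactor is multiplied by $s$. This set is invariant under $1+kt$, which permutes the $q$ other flags transitively. So $\sigma_{h,i}$ contributes the same factor, $s^{-1}q=s$. ∎

### 5.2. Gluing

Let $\epsilon$ be closed, with $m$ strands. Let $\nu$ be the number of pairs of strands which run through the same band in the same direction. Define
$$\operatorname{gl}\{d\}=(q-1)^{-m}s^{-\nu}\sum_\theta[X_{d,\theta}],\qquad \Psi=\operatorname{gl}\circ\psi.$$
Here $\theta$ runs over all choices of triangular gluing maps, and $X_{d,\theta}$ is the resulting object.

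**Lemma 5.2.** *The map $\Psi$ descends to $M_{\mathbb C}/vM_{\mathbb C}$.*

*Proof.* Both $\operatorname{gl}\sigma_{h,i}\{d\}$ and $\operatorname{gl}\sigma_{\bar h,i}\{d\}$ equal $(q-1)^{-m}s^{-\nu-e}\sum_\theta[X_{d,\theta}]$. The sum is over gluing maps under which the standard flags of $V_h$ and $V_{\bar h}$ differ exactly at step $i$, and which are triangular on the other edges. This proves the first relation.

For the second, take $T$ as in (3.3) for the side $\bar h$. Suppose first that $i$ and $i+1$ lie on different chords. By the proof of Lemma 5.1, these chords have no nonzero extension in the given order. So every differential occurring in $\psi(\cup_{h,i}T)$ has zero entry between the points $i,i+1$ of $\bar h$. The corresponding entry on $h$ is nonzero. No triangular gluing map exists, and both sides of the relation vanish at $v=0$.

In the remaining case, $\cup_{h,i}T$ consists of $T''$ and two short chords, $u$ on $h$ and $\bar u$ on $\bar h$. We must show that adding these chords multiplies $\Psi(T'')$ by $z^{-1}$. Fix a term $X=X_{d,\theta}$ of $\Psi(T'')$.

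Let $a$ be the parity of the earlier point of $u$, and put $\operatorname{sd}W=\dim W^a-\dim W^{a+1}$. For any complex $W$, the complex $\operatorname{Hom}_k(u,W)$ is acyclic and has $2\kappa=\operatorname{sd}W$. For $\bar u$ the sign is reversed.

Write $V_h=P\oplus P'$ for the points before and after $u$. Let $W$ and $\bar W$ be the sums of the spaces on the sides preceding $h$ and $\bar h$ in their disks. There are three factors.

1. Multiplication by $\{u\}*\{\bar u\}$ contributes $s^{\operatorname{sd}W-\operatorname{sd}\bar W+2\operatorname{sd}P}$.

2. A triangular extension of $\theta$ is given by a nonzero scalar and chain maps $u\to P$ and $V_h/P\to u$. There are $(q-1)q^{\dim P^{a+1}+\dim P'^a}$ choices. Also $m$ increases by $2$ and $\nu$ by $\dim V_h$. Together these contribute $(q-1)^{-1}s^{\operatorname{sd}P'-\operatorname{sd}P}$.

3. The off-diagonal chain maps in (2) are null-homotopic. They therefore lift to filtered chain maps at the vertices with no other diagonal blocks. Row and column operations then identify each glued object with $X\oplus C$, where $C$ is the contractible object formed from $u$ and $\bar u$. The complex $\operatorname{Hom}(C,X)$ is an iterated extension of $\operatorname{Hom}_k(u,W)$, $\operatorname{Hom}_k(\bar u,\bar W)$ and $\operatorname{Hom}_k(u,V_h)$. Since $\kappa(C,C)=0$ and $m(C)=2$, we get
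$$[X\oplus C]=s^{1-2\kappa(C,X)}[X]=s^{1-\operatorname{sd}W+\operatorname{sd}\bar W-\operatorname{sd}P-\operatorname{sd}P'}[X].$$

The product of the three factors is $s/(q-1)=z^{-1}$. ∎

**Lemma 5.3.** *For a layered tangle $T$ with closed boundary datum in a $\mathbb Z$-cover, $\Psi(\iota T)=\operatorname{Ind}\Psi(T)$. In particular, $\Psi$ takes stacking to the Hall product.*

*Proof.* Let $\mathfrak c$ be the space of filtered maps which lower the sheet. By associativity of $*$, we obtain $\psi(\iota T)$ from $\psi(T)$ by replacing each $\{d\}$ with
$$s^{-\dim\mathfrak c^0}\sum_{b\in\mathfrak c^1,\ (p_*d+b)^2=0}\{p_*d+b\}.$$

Put $\nu'=\nu(\iota T)-\nu(T)$, and choose one end $\bar h$ of each edge. Consider the even automorphisms of these spaces $V_{\bar h}$ which differ from the identity by a sheet-lowering map. They form a group of order $q^{\nu'}$. It acts freely on pairs $(b,\theta)$ without changing the glued object, and each orbit contains one pair in which $\theta$ preserves the sheets.

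These pairs consist exactly of a gluing map for $d$ in the cover and an admissible $b\in E_+^1$. Since $\dim\mathfrak c^0=\dim E^0_++\nu'$, all powers of $s^{\nu'}$ cancel. What remains is the formula of Lemma 4.2. ∎

### 5.3. The image

**Proposition 5.4.** *Every reduced object is isomorphic to a sum $\bigoplus_\gamma L_{\gamma,g_\gamma}$, with the $g_\gamma$ unique up to conjugacy.*

*The images under $\operatorname{gl}$ of the matchings without returns of dimension vector $\mathbf n$ span the same space as the $\mathbf Q_{\boldsymbol\lambda}$ of that dimension vector. Moreover, $\dim\mathbb C\otimes C_{\mathbf n}\le N_{\mathbf n}$.*

The first statement is the standard classification by bands (see [HKK]). We prove all three by the refinement procedure of Bédard and Lusztig [Lu].

*Proof.* *Step 1: Hecke algebras.* Let $G=\prod_hGL_{n_h}(k)$. Let $e\in\mathbb CG$ be the idempotent of a Borel subgroup. Let $e_G$ be the central idempotent of the irreducible representations which have a Borel-fixed vector. These are the unipotent representations.

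Put $V_h^0=V_{\bar h}^1=k^{n_h}$. Let $\mathcal D$ be the set of acyclic filtered differentials with zero diagonal blocks, modulo even filtered automorphisms with identity diagonal blocks. One copy of $G$ acts on the even spaces and another on the odd spaces, so $W=\mathbb C[\mathcal D]$ is a $G$-bimodule. Its space of coinvariants $W_G=W/[\mathbb CG,W]$ has as a basis the reduced objects $[X]$ of dimension vector $\mathbf n$.

For any closed $\epsilon$ of this dimension vector, Lemma 5.1 identifies $\mathbb C\otimes\mathcal L_\epsilon/\mathcal U_\epsilon$ with $eWe$. Crossings of opposite strands identify these copies of $eWe$ with one another. Crossings of parallel strands act by generators of the Hecke algebra $e\mathbb CGe$, on the left at one end of a band and on the right at the other. So $\mathbb C\otimes C_{\mathbf n}$ is a quotient of $eWe/[e\mathbb CGe,eWe]$.

By Morita equivalence, this last space is isomorphic to the image of $e_GW$ in $W_G$. We call this image the *unipotent part*. On matchings without returns, $\operatorname{gl}$ is a nonzero multiple of the natural map $eWe\to W_G$. It remains to classify the objects and compute the unipotent part.

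*Step 2: pairs of filtrations.* Consider a quiver $\Omega$ in which the arrows entering each vertex, and those leaving it, are linearly ordered. A *zip* on $\Omega$ consists of:

- a space at each vertex, with one filtration indexed by the incoming arrows and one indexed by the outgoing arrows;
- for each arrow, an isomorphism between the two graded pieces which it indexes.

Let $\Omega$ have the half-edges as vertices, with an arrow $h\to h'$ whenever $h'\ne\bar h$ lies at the same vertex as $\bar h$. Its closed paths are the cyclically reduced paths in $\Gamma$. We claim that $\mathcal D$ is the set of zips on the spaces $k^{n_h}$.

By the normal form, an element of $\mathcal D$ is a sum of chords, each belonging to an arrow of $\Omega$. Take two chords with ends of the same parity on a side $h$. If they belong to the same arrow, an even chain map between them acts by the same scalar at both ends. Otherwise an even filtered chain map which is nonzero on $V_h$ exists in exactly one direction. This direction is given by the cyclic order of the other ends, and the other diagonal blocks of the map vanish.

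The stabilizer in $G\times G$ therefore consists of the pairs in a product of two parabolic subgroups which have equal Levi components. This proves the claim.

*Step 3: refinement.* Fix the dimensions $n_a$ of the graded pieces, and put $G'=\prod_aGL_{n_a}(k)$. The corresponding zips form the set $G/U\times_{G'}U'\backslash G$, where $U$ and $U'$ are the unipotent radicals of the two parabolic subgroups. Their isomorphism classes are the $G'$-conjugacy classes in $U'\backslash G/U$.

Let $\Omega'$ be the quiver whose vertices are the arrows of $\Omega$ and whose arrows are the paths of length two. Two filtrations of a vector space can be split simultaneously. It follows that $U'\backslash G/U$, as a $G'\times G'$-set, is the set of zips on $\Omega'$ with spaces $k^{n_a}$. So passing to graded pieces, with the induced filtrations, is a bijection between isomorphism classes of zips on $\Omega$ and on $\Omega'$.

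This bijection preserves the unipotent part. Indeed, Harish-Chandra induction and restriction preserve the series of the trivial character of the diagonal torus [DM], which says that
$$e_G\,\mathbb C[G/U]=\mathbb C[G/U]\,e_{G'}.$$

Refinement preserves the total dimension $m$ and does not decrease the number of nonzero spaces. If that number stays the same, each nonzero space has just one incoming and one outgoing piece. After $m$ refinements, every zip is therefore supported on disjoint simple cycles. These cycles correspond to distinct primitive classes $\gamma$, and the zip is classified by their monodromies. This proves the first statement.

For fixed cycles and ranks, $e_G$ acts by projecting onto unipotent class functions of the monodromies. So the unipotent part has the basis
$$\sum_{(g_\gamma)}\ \prod_\gamma\chi_{\lambda_\gamma}(g_\gamma)\ \Big[\bigoplus_\gamma L_{\gamma,g_\gamma}\Big].\tag{5.1}$$
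In particular its dimension is $N_{\mathbf n}$.

*Step 4: normalization.* The complex $\operatorname{Hom}(L_{\gamma,g},L_{\gamma',g'})$ is a direct sum over the components of the fibre product of the two immersed cycles. On a component which is a path, the local systems are trivial, so its contribution is independent of $g$ and $g'$.

A closed component occurs only if $\gamma'=\gamma^{\pm1}$, and it is then unique. For $\gamma'=\gamma^{-1}$, all even maps on it are off-diagonal and closed. For $\gamma'=\gamma$ and $g'=g$, the closed even maps on it form $\mathfrak z(g)$.

Hence, for $X=\bigoplus L_{\gamma,g_\gamma}$ with fixed ranks, $[X]$ is a constant multiple of $s^{\sum\dim\mathfrak z(g_\gamma)}\langle X\rangle$. So (5.1) is a nonzero multiple of $\mathbf Q_{\boldsymbol\lambda}$. ∎

**Theorem 5.5.** *The map $\Psi$ induces an isomorphism of algebras $\mathbb C\otimes H^\circ(S)\to\mathrm{SH}_q(S)$.*

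*Proof.* By Proposition 5.4, Proposition 3.4 applies to $K=\mathbb C$ with $z=\sqrt q-1/\sqrt q$. Together with Theorem 3.1, it identifies $M_{\mathbb C}/vM_{\mathbb C}$ with $\mathbb C\otimes H^\circ(S)$. Lemmas 5.2 and 5.3 give a homomorphism from this algebra to $\operatorname{Hall}(\Gamma)$.

By Lemmas 3.3 and 5.1, the image of $M_{\le m}$ is spanned by the images under $\operatorname{gl}$ of matchings with at most $m$ strands and no returns. By Proposition 5.4, it has a basis consisting of the $\mathbf Q_{\boldsymbol\lambda}$ with at most $m$ strands. These are as numerous as the $\mathsf B_{\boldsymbol\lambda}$ which span $M_{\le m}$. So the homomorphism is injective, with image $\mathrm{SH}_q(S)$. ∎

Combining this with Theorem 1 gives the isomorphism of Theorem 2.

## 6. Further properties

Let $Q_\lambda\in\mathbb C\otimes\Lambda$ be the closure of a primitive idempotent of type $\lambda$ in the Hecke algebra [AM]. Put $Q_{\boldsymbol\lambda}=\Psi^{-1}(\mathbf Q_{\boldsymbol\lambda})$.

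**Proposition 6.1.** *The elements $Q_{\boldsymbol\lambda}$ do not depend on the spine or on the ordering of its sides, and so they are permuted by the mapping class group. If $\boldsymbol\lambda$ is supported on one simple class $\gamma$, then $Q_{\boldsymbol\lambda}$ is the curve $\gamma$ decorated by $Q_{\lambda_\gamma}$.*

*Proof.* Suppose first that $\gamma$ is an embedded cycle of $\Gamma$ with $l$ edges. Identify the Hecke algebra on $n$ strands with $e\,\mathbb C[GL_n(k)]\,e$ as in Section 5.3. The trivial closed braid is the closure of the tangle which joins the $i$th points at height $i$ in each disk. The map $\psi$ sends this tangle to the orbit of the identity matrices.

For an element $x=\sum x(g)g$ of the Hecke algebra, Lemma 5.1 and the definition of $\operatorname{gl}$ now give
$$\Psi(\hat x)=s^{l\binom n2}\sum_gx(g)[L_{\gamma,g}]=\sum_gx(g)\,s^{\dim\mathfrak z(g)}\langle L_{\gamma,g}\rangle .$$
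Modulo commutators, a primitive idempotent of type $\lambda$ equals $|GL_n(k)|^{-1}\sum_g\chi_\lambda(g)g$. This proves the last statement for embedded cycles.

Next, choose an interval $J$ of half-edges at a vertex and replace it by a single half-edge $h$. Attach $h$ to a new vertex with half-edges $\bar h<J$. Any two spines are related by expanding and collapsing edges [Ha], so they are related by these splittings, their inverses, and rotations of the order at a vertex. A rotation is obtained by splitting off all but the last half-edge and then undoing the splitting of a single half-edge. It therefore suffices to consider one splitting $\Gamma'$ of $\Gamma$.

Define a functor $\mathcal F(\Gamma)\to\mathcal F(\Gamma')$ by taking $V_h$ to be the subquotient complex $V_J$, and placing the cone of its identity map at the new vertex. The functor is injective on morphisms. The cokernel is a cone of the identity on the complex of all linear maps between the spaces $V_J$, so it is acyclic.

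The functor sends $L_{\gamma,g}$ to $L_{\gamma,\pm g}$ up to homotopy. Unipotent characters are unchanged by scalar multiplication, so it preserves each $\mathbf Q_{\boldsymbol\lambda}$. It is defined on all covers and commutes with $p_*$ and with twisting. By the invariance of (4.1), it commutes with $\operatorname{Ind}$.

The two maps $\Psi$ agree on closed braids around embedded cycles, by the first calculation. By Lemmas 2.2 and 5.3 they agree on all tower links. This proves independence of the spine.

Finally, let $\gamma$ be any simple class, and choose a tower at whose top it is an embedded cycle. At each stage, the translates of the lifted curve are disjoint up to isotopy and are not parallel. So $E_+$ is a sum over path components as in Step 4 of Proposition 5.4. Collapsing such a path reduces its complex to copies of the complex $\mathfrak b$ of two disjoint chords, which is acyclic. There is thus only one class $[b]$, and $\operatorname{Ind}\langle X\rangle=\langle p_*X\rangle$. The last statement follows from the case of embedded cycles. ∎

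**Proposition 6.2.** *Let $\operatorname{tr}$ be the coefficient of $\langle0\rangle$. Then $\operatorname{tr}(\mathbf Q_{\boldsymbol\lambda}\mathbf Q_{\boldsymbol\mu^*})=\delta_{\boldsymbol\lambda\boldsymbol\mu}$.*

*Proof.* The object $(X\oplus Y)_\xi$ is contractible exactly when $\xi:X\to Y[1]$ is an equivalence. In that case we may take $\xi$ to be the identity. Put $E=\operatorname{End}(X)$. The rank $r$ of the endomorphism complex is $\dim E$ for the cone, and $\dim E-\dim H^*(E)$ for the direct sum. By Lemma 4.1, $\rho(\xi)=2\dim H^0(E)$. Therefore
$$\operatorname{tr}\big(\langle X\rangle\langle X[1]\rangle\big)=\frac{|H^0(E)^\times|}{|H^0(E)|}.$$

This ratio is unchanged on dividing the algebra by a nilpotent ideal. Let $X=\bigoplus L_{\gamma,g_\gamma}$. Passing repeatedly to graded pieces, as in Proposition 5.4, gives a surjection $H^0(E)\to\prod\mathfrak z(g_\gamma)$ with nilpotent kernel. So the ratio is $\prod|\mathfrak z(g_\gamma)^\times|\,q^{-\dim\mathfrak z(g_\gamma)}$.

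We have $L_{\gamma,g}[1]\cong L_{\gamma^{-1},\pm g^{-1}}$. Hence the trace in the statement vanishes unless $|\lambda_\gamma|=|\mu_\gamma|$ for all $\gamma$. In that case it equals
$$\prod_\gamma\ \sum_{[g]}\frac{\chi_{\lambda_\gamma}(g)\,\chi_{\mu_\gamma}(g^{-1})}{|\mathfrak z(g)^\times|},$$
where the sums are over conjugacy classes. By orthogonality of characters this is $\delta_{\boldsymbol\lambda\boldsymbol\mu}$. ∎

The formula shows that $\operatorname{tr}(xy)=\operatorname{tr}(yx)$. Since $\operatorname{tr}$ is the coefficient of $Q_\emptyset$, it is invariant under the mapping class group. This completes the proofs of Theorems 2 and 3.
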